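# No uniform test for the equality of ordinary and symbolic powers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Huneke asked whether the equality of all ordinary and symbolic powers of a prime ideal in a regular ring can be tested on a range of exponents depending only on the ring. We show that it cannot. For every $N$, over any algebraically closed field, we construct a smooth curve in $\mathbb P^3$ whose ideal $P$ satisfies $P^{(n)}=P^n$ exactly when $n\le N$. We determine all containments $P^{(a)}\subseteq P^b$ for these curves. From one of them we build a homogeneous ideal whose symbolic depth function is not eventually periodic, which solves a problem of Nguyen and Trung.

## 1. Introduction

Throughout, $K$ is an algebraically closed field of any characteristic. The symbolic power $I^{(n)}$ is the intersection of the primary components of $I^n$ at the minimal primes of $I$, and $I^{(0)}$ is the unit ideal.

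The following uniformity problem is due to Huneke; see [HR, Question 31] and the discussion preceding it.

**Question.** Let $R$ be a regular local ring or a polynomial ring. Is there a number $N$ depending only on $R$, for instance $\dim R$, such that every prime $P$ with $P^{(n)}=P^n$ for $n\le N$ has $P^{(n)}=P^n$ for all $n$?

### Previous results

- Huneke [Hu, Corollaries 2.5 and 2.6] gave a positive answer in dimension three, where $N=2$ suffices, and for Gorenstein primes of height three in dimension four. Hosry, Kim and Validashti [HKV] treated further classes of one-dimensional primes.
- For arithmetically Cohen–Macaulay local complete intersections of codimension two in $\mathbb P^r$, it suffices to test $n=r$; see Morey [Mo] and Cooper et al. [C+].
- For square-free monomial ideals, a bound in the number of variables follows from [HHT, Theorem 5.6]. Montaño and Núñez-Betancourt [MN] proved the sharp bound $\lceil\mu/2\rceil$, where $\mu$ is the number of generators.
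- In the negative direction, Guardo, Harbourne and Van Tuyl [GHV] showed, using unions of lines in $\mathbb P^3$, that testing up to the height is not enough.

To our knowledge, no prime or radical ideal was known whose first failure of equality occurs beyond $\dim R$.

### New results

Let $R=K[x_0,x_1,x_2,x_3]$ and $\mathfrak m=(x_0,\dots,x_3)$.

**Theorem A.** *For every $N\ge1$ there is a smooth irreducible curve in $\mathbb P^3$ whose ideal $P\subset R$ satisfies*
$$P^{(n)}=P^n\iff n\le N.$$
*More generally, whenever $2\le h\le d-2$, primes of height $h$ with this property exist in $K[x_1,\dots,x_d]$, in its localization at the origin, and in $K[[x_1,\dots,x_d]]$.*

So no finite set of exponents depending only on the ring can serve as a test. By Huneke's theorem, four is the least dimension in which this can happen. We do not settle the variant of the question restricted to primes of height $d-1$, which is the one studied in [HKV].

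Theorem A follows from an exact formula. Put $\tau=(3+\sqrt5)/2$, and write $\lambda'$ for the Galois conjugate of $\lambda\in\mathbb Z[\tau]$. Recall that the *resurgence* of $P$ is $\rho(P)=\sup\{a/b: P^{(a)}\not\subseteq P^b\}$ [BH].

**Theorem B.** *There is a smooth quartic surface $S\subset\mathbb P^3$ with the following property. Let $\lambda\in\mathbb Z[\tau]$ satisfy $\lambda>4$ and $0<\lambda'<\lambda$. Then $S$ contains a smooth irreducible curve of degree $2(\lambda+\lambda')$ and genus $1+2\lambda\lambda'$ whose ideal $P$ satisfies, for all $a,b\ge1$,*
$$P^{(a)}\subseteq P^b\iff\lceil a\lambda\rceil\ge b\lceil\lambda\rceil .$$
*All powers of $P$ are integrally closed, and $\rho(P)$ is the irrational number $\lceil\lambda\rceil/\lambda$.*

For example, $\lambda=\tau^2$ gives a curve of degree 14 and genus 3 with $P^{(n)}=P^n$ exactly for $n\le6$.

Nguyen and Trung [NT] proved that every eventually periodic positive integer function is the depth function of the symbolic powers of some homogeneous ideal. In their introduction they raise the problem of whether any other symbolic depth function exists.

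**Theorem C.** *There is a homogeneous ideal $I$ in a polynomial ring $B$ in twelve variables over $K$ such that $n\mapsto\operatorname{depth}B/I^{(n)}$ is not constant on any infinite arithmetic progression. In particular, this function is not eventually periodic.*

### Method

We use the central idea of Gitler, Reyes and Villarreal [GRV, §§3–4]. For a square-free monomial ideal, the symbolic powers correspond to the lattice points of one cone, the Simis cone. The integral closures of the ordinary powers correspond to the lattice points of a smaller cone, the Rees cone. Equality of powers therefore splits into two conditions: the ideal is normal, and no lattice point lies between the two cones.

A fixed ring contains only finitely many square-free monomial ideals, so we carry this picture over to the Picard lattice of a quartic surface. Record a form by its degree $e$ and its order of vanishing $n$ along the curve. Modulo the quartic, the two cones become
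$$\{e\ge\lambda n\}\quad\text{and}\quad\{e\ge\lceil\lambda\rceil n\}.$$
We prove that normality always holds. We then make the wedge between the cones so thin that its first lattice point has height $N+1$.

Curves on K3 surfaces with irrational cones were used by Cutkosky [Cu] and in [CHST] to obtain irrational asymptotic invariants. Our surface is Cayley's determinantal quartic; see [FGGL]. We prove what we need about it.

## 2. The surface

Let $T(x,y,z)$ be a general trilinear form on $K^4\times K^4\times K^4$. Fixing one argument gives a $4\times4$ matrix whose entries are linear in that argument. Let $S_0,S_1,S_2\subset\mathbb P^3$ be the zero schemes of the three determinants.

The determinant hypersurface in $\mathbb P^{15}$ is smooth outside the locus of matrices of rank at most two, which has codimension four in $\mathbb P^{15}$. By Bertini's theorem, each $S_i$ is a smooth quartic, and its matrix has rank exactly three at every point of $S_i$. Put $S=S_0$. Its canonical bundle is trivial.

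**Lemma 2.1.** *There are very ample classes $L_j\in\operatorname{Pic}S$, for $j\in\mathbb Z$, with $L_0=\mathcal O_S(1)$, such that:*

1. *For each $j$, the surface $S$ embeds in $\mathbb P^3\times\mathbb P^3$ as a complete intersection of four divisors of type $(1,1)$, with $\mathcal O(1,0)$ and $\mathcal O(0,1)$ restricting to $L_j$ and $L_{j+1}$.*
2. *$L_{j-1}+L_{j+1}=3L_j$.*
3. *$L_j^2=4$ and $L_j\cdot L_{j+1}=6$.*

*Proof.* Consider the subscheme $\{(x,y):T(x,y,\cdot)=0\}$ of $\mathbb P^3\times\mathbb P^3$, which is cut out by four bilinear equations. Near a point of $S_0$, row and column operations bring the matrix $T(x,\cdot,\cdot)$ to the form $\operatorname{diag}(1,1,1,f)$, where $f$ is a local equation of $S_0$. Hence the first projection maps this subscheme isomorphically onto $S_0$. Likewise, the second maps it isomorphically onto $S_1$.

Permuting the arguments cyclically, we obtain isomorphisms $\sigma_i:S_i\to S_{i+1}$, with indices modulo 3, whose graphs are such complete intersections. Define $\varphi_j:S\to S_{j\bmod 3}\subset\mathbb P^3$ for all $j\in\mathbb Z$ by $\varphi_0=\mathrm{id}$ and $\varphi_{j+1}=\sigma_j\varphi_j$. Set $L_j=\varphi_j^*\mathcal O(1)$. This gives (1), and (3) follows by intersecting in $\mathbb P^3\times\mathbb P^3$.

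For $s\in S$, the matrix at $\varphi_j(s)$ has rank three, and its two kernels (left and right) are spanned by $\varphi_{j-1}(s)$ and $\varphi_{j+1}(s)$. Its adjugate is therefore a nonzero multiple of the tensor product of these two vectors. So the morphism $S\to\mathbb P^{15}$ given by the cubic entries of the adjugate is the Segre product of $\varphi_{j-1}$ and $\varphi_{j+1}$. Pulling back $\mathcal O(1)$ gives (2). ∎

By (3), the group $\Lambda=\mathbb ZL_0+\mathbb ZL_1$ is free of rank two. By (2), each pair $L_j,L_{j+1}$ is a basis of it.

Let $p:\Lambda\to\mathbb Z[\tau]$ be the group isomorphism with $p(L_0)=1$ and $p(L_1)=\tau$. Since $\tau'=\tau^{-1}$ and $\tau+\tau^{-1}=3$, we have $p(L_j)=\tau^j$ for all $j$. Checking on the basis $L_0,L_1$ gives
$$D\cdot E=2\big(p(D)\,p(E)'+p(D)'\,p(E)\big).\tag{2.1}$$
Call $D\in\Lambda$ *positive* if $p(D)>0$ and $p(D)'>0$.

**Lemma 2.2.** *Let $0\ne D\in\Lambda$. Then $H^0(S,D)\neq0$ if and only if $D$ is positive. In that case $D$ is very ample, $H^1(S,D)=0$, and $H^0(S,D)^{\otimes n}\to H^0(S,nD)$ is surjective for all $n\ge1$.*

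*Proof.* If $D$ is effective, then
$$0<D\cdot L_j=2\big(p(D)\tau^{-j}+p(D)'\tau^j\big)\quad\text{for all }j.$$
Letting $j\to\pm\infty$ gives $p(D)\ge0$ and $p(D)'\ge0$. Neither is zero, because $D\ne0$.

Conversely, let $D$ be positive. Choose $j$ with $\tau^{2j}\le p(D)/p(D)'\le\tau^{2j+2}$. Then $D=aL_j+bL_{j+1}$ with $a,b\ge0$. These coefficients are integers because $L_j,L_{j+1}$ is a basis. Hence $D$ is very ample.

By Lemma 2.1(1), the sheaf $\mathcal O_S(D)$ has a Koszul resolution on $\mathbb P^3\times\mathbb P^3$ with terms
$$\mathcal K_i=\mathcal O(a-i,b-i)^{\oplus\binom4i},\qquad 0\le i\le4.$$
A line bundle on $\mathbb P^3\times\mathbb P^3$ has cohomology only in degrees $0,3,6$, and its $H^3$ vanishes if both of its degrees are at least $-3$. Therefore
$$H^{i+1}(\mathcal K_i)=0\ \ (0\le i\le4),\qquad H^i(\mathcal K_i)=0\ \ (1\le i\le4).$$
The first set of vanishings gives $H^1(S,D)=0$. The second shows that every section of $D$ is the restriction of a form of bidegree $(a,b)$. The same holds for $nD$, and every form of bidegree $(na,nb)$ is a sum of products of $n$ forms of bidegree $(a,b)$. ∎

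## 3. The two cones

Fix $\lambda$ as in Theorem B. It is irrational, since $\lambda\ne\lambda'$. Put
$$L=L_0,\qquad m=\lceil\lambda\rceil\ge5.$$
The class $p^{-1}(\lambda)$ is positive, hence very ample, so it contains a smooth irreducible curve $C$. By (2.1) and adjunction, $C$ has degree $2(\lambda+\lambda')$ and genus $1+2\lambda\lambda'$.

Let $P$ be the ideal of $C$, let $\mathcal I$ be its ideal sheaf on $\mathbb P^3$, and let $F\in P$ be the equation of $S$. For $n\ge1$ and $e\in\mathbb Z$, the class $eL-nC$ is nonzero. Since $\lambda'<\lambda$, Lemma 2.2 gives
$$H^0(S,eL-nC)\ne0\iff eL-nC\text{ is positive}\iff e>n\lambda.\tag{3.1}$$

We first show that every section in this cone comes from a symbolic power.

**Lemma 3.1.** *For $n\ge1$ and $e\in\mathbb Z$, restriction to $S$ gives an exact sequence*
$$0\to (P^{(n-1)})_{e-4}\xrightarrow{\ F\ }(P^{(n)})_e\to H^0(S,eL-nC)\to0 .$$
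*In particular, $P^{(n)}:F=P^{(n-1)}$.*

*Proof.* The sheaves $\mathcal I^k/\mathcal I^{k+1}$ are locally free on $C$. So $\mathcal O_{\mathbb P^3}/\mathcal I^n$ has no embedded points, and $(P^{(n)})_e=H^0(\mathcal I^n(e))$.

At a point of $C$ we can write $\mathcal I=(f,g)$, where $f$ is a local equation of $S$ and $f,g$ are part of a regular system of parameters. Thus $\mathcal I^n:f=\mathcal I^{n-1}$, and there is an exact sequence
$$0\to\mathcal I^{n-1}(e-4)\xrightarrow{\ F\ }\mathcal I^n(e)\to\mathcal O_S(eL-nC)\to0.\tag{3.2}$$

We claim that $H^1(\mathcal I^n(e))=0$ whenever $n\ge0$ and $e>n\lambda$. This is clear for $n=0$. For $n\ge1$, the hypothesis $\lambda>4$ gives $e-4>(n-1)\lambda$. So the left term of (3.2) has no $H^1$, by induction. The right term has no $H^1$ by (3.1) and Lemma 2.2. This proves the claim.

Now take global sections in (3.2). If $e>n\lambda$, the last map is surjective by the claim applied to $\mathcal I^{n-1}(e-4)$. Otherwise its target is zero by (3.1). ∎

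The next lemma is the normality step.

**Lemma 3.2.** *If $n\ge1$ and $e\ge mn$, then $(P^n)_e\to H^0(S,eL-nC)$ is surjective.*

*Proof.* The class $H=mL-C$ is positive. Write $e=mn+i$ with $i\ge0$, so that $eL-nC=nH+iL$. By Lemma 3.1, all sections of $H$ and of $H+iL$ lift to $P$. It therefore suffices to show that
$$H^0(S,H+iL)\otimes H^0(S,H)^{\otimes(n-1)}\to H^0(S,nH+iL)$$
is surjective. For $i=0$ this is Lemma 2.2.

For $i\ge1$ we use Mumford's theorem [La, Theorem 1.8.5]. It says that if $H$ is ample and globally generated, and $H^j(\mathcal F(-jH))=0$ for all $j>0$, then
$$H^0(\mathcal F(kH))\otimes H^0(H)\to H^0(\mathcal F((k+1)H))$$
is surjective for every $k\ge0$.

Take $\mathcal F=\mathcal O_S(H+iL)$. Then $H^1(\mathcal F(-H))=H^1(S,iL)=0$. By Serre duality,
$$H^2(\mathcal F(-2H))\cong H^0(S,(m-i)L-C)^*,$$
and this vanishes by (3.1), because $m-i<\lambda$. ∎

The facet $e=mn$ of the smaller cone corresponds to a valuation on $R$. For a nonzero form $f$, set
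$$w(f)=\deg f+(m-4)\operatorname{ord}_F(f).$$
Equivalently, $w(F^jg)=mj+\deg g$ when $F\nmid g$. For an arbitrary polynomial, take the minimum over its homogeneous components, with $w(0)=\infty$.

To see that $w$ is a valuation, embed $R$ in $R[X]$ by $\sum f_e\mapsto\sum f_eX^e$. Then $w$ is the restriction of the Gauss extension of $(m-4)\operatorname{ord}_F$ that gives $X$ the value 1. Let
$$\mathfrak a_k=\{f\in R:w(f)\ge k\}.$$
This is a homogeneous, integrally closed ideal.

**Proposition 3.3.** *For every $n\ge0$:*

1. *$P^n=P^{(n)}\cap\mathfrak a_{mn}$.*
2. *The least value of $w$ on $P^{(n)}$ is $\lceil n\lambda\rceil$, and it is attained by a form.*
3. *$\mathfrak a_{mn}=J^n$, where $J=(F)+\mathfrak m^m$.*

*Proof.* All three statements are trivial for $n=0$, so let $n\ge1$.

(1) By (3.1), a form in $P$ is either divisible by $F$ or has degree at least $m$. Hence $P\subseteq\mathfrak a_m$, and so $P^n\subseteq P^{(n)}\cap\mathfrak a_{mn}$.

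For the converse we use induction on $n$. Let $f\in P^{(n)}$ be a nonzero form of degree $e$ with $w(f)\ge mn$.

- Suppose $e<mn$. Then $w(f)>e$, so $f=Ff_1$. We have $f_1\in P^{(n-1)}$ by Lemma 3.1, and $w(f_1)=w(f)-m\ge m(n-1)$.
- Suppose $e\ge mn$. Lemmas 3.1 and 3.2 give $f=g+Ff_1$ with $g\in(P^n)_e$ and $f_1\in(P^{(n-1)})_{e-4}$. Here $w(f_1)\ge e-4\ge m(n-1)$.

In both cases $f_1\in P^{n-1}$ by induction, so $f\in P^n$.

(2) Let $f=F^jg\in P^{(n)}$ be a nonzero form with $F\nmid g$. If $j\ge n$, then $w(f)\ge mn>n\lambda$. If $j<n$, then $g\in P^{(n-j)}$ by Lemma 3.1, and $g$ has nonzero restriction to $S$. By (3.1), $\deg g>(n-j)\lambda$, so
$$w(f)=mj+\deg g>n\lambda.$$
Thus $w\ge\lceil n\lambda\rceil$ on $P^{(n)}$. By (3.1) and Lemma 3.1, $P^{(n)}$ contains a form of degree $\lceil n\lambda\rceil$ that is not divisible by $F$. This form attains the bound.

(3) Since $J\subseteq\mathfrak a_m$, we have $J^n\subseteq\mathfrak a_{mn}$. Conversely, a form $F^jg$ with $mj+\deg g\ge mn$ lies in $(F^n)$ if $j\ge n$, and in $F^j\mathfrak m^{m(n-j)}$ otherwise. ∎

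## 4. Proofs of Theorems A and B

**Proof of Theorem B.** If $P^{(a)}\subseteq P^b$, then Proposition 3.3(1) and (2) give $\lceil a\lambda\rceil\ge bm$.

Conversely, suppose $\lceil a\lambda\rceil\ge bm$. Since $am\ge\lceil a\lambda\rceil$, we have $a\ge b$. Hence
$$P^{(a)}\subseteq P^{(b)}\cap\mathfrak a_{bm}=P^b.$$

The ideal $P^{(n)}$ is integrally closed, being the contraction of a power of the maximal ideal of the regular local ring $R_P$. So $P^n=P^{(n)}\cap\mathfrak a_{mn}$ is integrally closed.

If $P^{(a)}\not\subseteq P^b$, then $a\lambda<bm$. If $a\lambda<bm$, then $\lceil ka\lambda\rceil<kbm$ for all large $k$, so $P^{(ka)}\not\subseteq P^{kb}$. Hence $\rho(P)=m/\lambda$. ∎

**Proof of Theorem A.** For an integer $\beta\ge1$, the number $\lambda=2+\beta\tau$ satisfies the hypotheses of Theorem B. Put $\theta=\lceil\lambda\rceil-\lambda$. Then
$$\lceil n\lambda\rceil=n\lceil\lambda\rceil-\lfloor n\theta\rfloor,$$
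so $P^{(n)}=P^n$ if and only if $n\theta<1$.

Since $\tau$ is irrational, the values of $\theta$ are dense in $(0,1)$ as $\beta$ varies. Choose $\beta$ with $1/(N+1)<\theta<1/N$. Then equality holds exactly for $n\le N$.

For other heights and dimensions, adjoin a variable $y$. The prime $PR[y]$ has the same property as $P$. For $Q=(P,y)$ we have
$$Q^n=\bigoplus_{j\ge0}P^{n-j}y^j,\qquad Q^{(n)}=\bigoplus_{j\ge0}P^{(n-j)}y^j,$$
where nonpositive powers mean $R$. So $Q^{(n)}=Q^n$ if and only if $n\le N$. Repeating these two operations gives a homogeneous prime for every pair $(h,d)$ with $2\le h\le d-2$.

Localizing at the origin and completing are flat, and they preserve strict inclusions of homogeneous ideals. A homogeneous prime stays prime in the completion, because the associated graded ring of the completed quotient is a domain. By flatness, its symbolic powers extend to the symbolic powers of the extended prime. This proves the local statements. ∎

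## 5. Proof of Theorem C

Take $\lambda=\tau^2=6.854\ldots$ in Section 3. Then $\lambda+\lambda^{-1}=7$, so
$$m=7,\qquad\theta:=7-\lambda=\lambda^{-1}=0.1458\ldots,\qquad J=(F)+\mathfrak m^7 .$$
Since $(\lambda-1)\theta=\lambda-6$, for all real $M$ and $k$ we have
$$\lambda(M-k)+k=6M+(\lambda-1)(\theta M-k).\tag{5.1}$$

### The ideal

Let
$$B_1=K[x_0,\dots,x_3,s,u],\qquad B_2=K[y_0,\dots,y_3,t,v],\qquad B=B_1\otimes_KB_2,$$
and let $\mathfrak n$ be the homogeneous maximal ideal of $B$. Write $P_x,J_x$ and $P_y,J_y$ for the ideals of $B$ generated by the copies of $P,J$ in the variables $x$ and $y$. The ideals
$$\mathfrak q_1=(s,t)+P_y,\qquad\mathfrak q_2=P_x+P_y$$
are prime, since $K$ is algebraically closed. Define
$$V=J_x+(s,u),\qquad W=\big(J_y+(t^7)\big)^6+(v),$$
$$I=\mathfrak q_1^{(7)}\cap\mathfrak q_2^{(7)}\cap V\cap W .$$

The powers of $V$ and $W$ are extended from ideals primary to the homogeneous maximal ideals of $B_1$ and $B_2$, so they are primary. The four primes $\mathfrak q_1,\mathfrak q_2,\sqrt V,\sqrt W$ are pairwise incomparable. Localizing at each of them gives
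$$I^{(n)}=U_n\cap V^n\cap W^n,\qquad U_n:=\mathfrak q_1^{(7n)}\cap\mathfrak q_2^{(7n)}.$$

For ideals $I_1,I_2$ in disjoint sets of variables, the binomial formula of [HNTT] states that $(I_1+I_2)^{(M)}=\sum_kI_1^{(k)}I_2^{(M-k)}$. We apply it to $\mathfrak q_1\cap\mathfrak q_2=\big((s,t)\cap P_x\big)+P_y$ and obtain
$$U_n=\sum_{k=0}^{7n}(s,t)^kP_x^{(k)}P_y^{(7n-k)}.\tag{5.2}$$

### From depth to a containment

The following lemma adapts a device of Nguyen and Trung [NT, §4]. Put
$$Z_n=U_n\big/\big((U_n\cap V^n)+(U_n\cap W^n)\big).$$

**Lemma 5.1.** *The depth of $B/I^{(n)}$ is $1$ if $Z_n\ne0$, and at least $2$ if $Z_n=0$.*

*Proof.* Let $E=U_n/I^{(n)}$. The variables $u,v$ do not occur in the generators of $U_n$, so $\operatorname{depth}B/U_n\ge2$. Hence
$$H^i_{\mathfrak n}(E)\cong H^i_{\mathfrak n}(B/I^{(n)})\quad\text{for }i=0,1.$$

Let $E_V=U_n/(U_n\cap V^n)$, which is the kernel of the surjection $B/V^n\to B/(U_n+V^n)$. The source has depth 6, and $v$ is a nonzerodivisor on the target. So $H^0_{\mathfrak n}(E_V)=H^1_{\mathfrak n}(E_V)=0$. The same holds for $E_W=U_n/(U_n\cap W^n)$, using $u$ in place of $v$.

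The module $Z_n$ has finite length, because it is annihilated by the $\mathfrak n$-primary ideal $V^n+W^n$. The exact sequence
$$0\to E\to E_V\oplus E_W\to Z_n\to0$$
now gives $H^0_{\mathfrak n}(E)=0$ and $H^1_{\mathfrak n}(E)\cong Z_n$. ∎

### Dependence on the fractional part of $n\theta$

**Lemma 5.2.** *Let $n\ge1$, and write $n\theta=r+\xi$ with $r\in\mathbb Z$ and $0<\xi<1$.*

1. *If $\xi<0.02$, then $Z_n=0$.*
2. *If $0.9<\xi<0.95$, then $Z_n\ne0$.*

*Proof.* Put $M=7n$, so that $\theta M=7r+7\xi$. By Proposition 3.3(3), a form $f\in R$ lies in $J^a$ if and only if $w(f)\ge7a$.

(1) By (5.2), $U_n$ is generated by the products
$$h=s^jt^{k-j}f(x)g(y),\qquad0\le j\le k\le M,$$
where $f\in P^{(k)}$ and $g\in P^{(M-k)}$ are nonzero forms. It suffices to show that each such $h$ lies in $V^n$ or in $W^n$.

Suppose $h\notin V^n$. Then $j+\lfloor w(f)/7\rfloor\le n-1$. Together with Proposition 3.3(2), this gives
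$$\lambda k\le w(f)\le M-1-7j.$$
Multiply by $\theta$, and use $7\xi<0.14<\theta$ and $7\theta>1$:
$$k\le7r+7\xi-\theta-7\theta j<7r-j.$$
Since $k$ is an integer, $k\le7r-j-1$, and so $\theta M-k>j+1$. By Proposition 3.3(2) and (5.1),
$$w(g)+k-j\ \ge\ \lambda(M-k)+k-j\ >\ 6M+(\lambda-1)(j+1)-j\ >\ 6M+5.$$
Therefore
$$7\left(\left\lfloor\frac{w(g)}7\right\rfloor+\left\lfloor\frac{k-j}7\right\rfloor\right)\ge w(g)+k-j-12>7(6n-1).$$
So the two floors sum to at least $6n$. It follows that $t^{k-j}g(y)\in(J_y+(t^7))^{6n}\subseteq W^n$, and hence $h\in W^n$.

(2) Let $k=7r+6$ and $\delta=\theta M-k=7\xi-6$. Then $0.3<\delta<0.65$ and $0<k<M$. By Proposition 3.3(2), there are forms $f\in P^{(k)}$ and $g\in P^{(M-k)}$ with
$$w(f)=\lceil\lambda k\rceil,\qquad w(g)=\lceil\lambda(M-k)\rceil.$$
By (5.2), the product $h=f(x)\,t^kg(y)$ lies in $U_n$.

We have $\lambda k=M-\lambda\delta<M-1$, so $w(f)<7n$ and $f\notin J^n$. Setting $s=u=0$ shows that $f(x)\notin V^n$.

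By (5.1), $\lambda(M-k)+k=6M+(\lambda-1)\delta<6M+4$. Hence
$$w(g)\le6M+4-k=7(6n-r)-2,$$
so $g\notin J^{6n-r}$. Since $\lfloor k/7\rfloor=r$, the coefficient of $t^kv^0$ in any element of $W^n\cap B_2$ lies in the copy of $J^{6n-r}$ in $K[y_0,\dots,y_3]$. Thus $t^kg(y)\notin W^n$.

The image of $h$ in
$$B/(V^n+W^n)=\big(B_1/(V^n\cap B_1)\big)\otimes_K\big(B_2/(W^n\cap B_2)\big)$$
is a tensor product of two nonzero vectors, so it is nonzero. Hence $U_n\not\subseteq V^n+W^n$, and $Z_n\ne0$. ∎

Since $\theta$ is irrational, the fractional parts of $n\theta$ are dense in $(0,1)$ as $n$ runs through any infinite arithmetic progression. By Lemmas 5.1 and 5.2, every such progression contains infinitely many $n$ with $\operatorname{depth}B/I^{(n)}=1$, and infinitely many with $\operatorname{depth}B/I^{(n)}\ge2$. This proves Theorem C. ∎
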